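\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbf R}}
\newcommand{\nn}{{\mathbf n}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\eqr}[1]{(\ref{#1})}

\title{Level Set Method; second differences in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Viscosity solutions of the level set equation for motion by mean curvature are Lipschitz. Second order regularity has been known for monotone fronts, and for surfaces in $\RR^3$ up to the first singular time. We prove a sharp bound for second differences that holds in all dimensions, on all levels and for all time. It implies that on every line segment the solution either is monotone or oscillates by at most a constant times the square of the length, and that the solution is pointwise $C^{1,1}$ at every singular point. At the first singular time of a level, we show that the solution is twice differentiable, with vanishing Hessian and time derivative, at every singularity other than the round spheres and cylinders. Nothing is assumed about the multiplicity, smoothness or uniqueness of tangent flows. An example shows that off the singular set the solution need not even be differentiable.
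\end{abstract}
\maketitle

\section{Introduction}

The level set method of Osher and Sethian, \cite{OS}, represents a moving front as a level set of a function, and evolves the function so that all of its level sets obey the law of the front. Fronts can then merge and break with no change in the description. For motion by mean curvature in $\RR^{n+1}$, the equation is
\begin{align}	\label{e:lse}
	u_t=|\nabla u|\,\dv\,\frac{\nabla u}{|\nabla u|}\, ,\qquad u(\cdot,0)=u_0\, .
\end{align}
It diffuses only along the levels, and it has no classical meaning where $\nabla u=0$. Evans and Spruck, \cite{ES}, and Chen, Giga and Goto, \cite{ChGG}, showed that it has a unique viscosity solution, which is Lipschitz for smooth initial data. This leaves the question of how much more regular the solution is. Colding and Minicozzi, \cite{CM4}, present it as Hilbert's 19th problem for \eqr{e:lse}.

There are answers in two cases. For a mean convex front, $u$ reduces to the arrival time, which is twice differentiable, \cite{CM2}, and $C^2$ only in rigid situations, \cite{CM3}. For a closed surface in $\RR^3$, it is shown in \cite{CM4} that the Hessian is bounded along the level up to its first singular time; twice differentiability at that time is announced there. Both answers rest on a description of the singularities. The first uses White's theory of mean convex flows, \cite{W1,W2}. The second uses the smoothness, multiplicity one, \cite{BK}, and uniqueness of tangent flows, the structure of their ends, and mean convex neighborhoods. No such description is available in general. In higher dimensions tangent flows can be singular, \cite{V}, and multiplicity one is open. Past the first singular time, levels can fatten.

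We show that there is a second order estimate that needs none of this. Throughout, $u_0\in C^\infty(\RR^{n+1})$ is constant outside a compact set, $u$ is the viscosity solution of \eqr{e:lse}, and $\kappa=\sup\|\Hess_{u_0}\|>0$, in the operator norm.

\begin{Thm}	\label{t:secant}
{\it The secant estimate.} Let $t\geq0$, and let $x_0,x_1,x_2$ be points on a line, in this order. If $u(x_2,t)>u(x_1,t)$, then
\begin{align}	\label{e:secant}
	u(x_0,t)-u(x_1,t)\leq\frac\kappa2\,|x_0-x_1|\,|x_0-x_2|\, .
\end{align}
\end{Thm}

The same holds for $-u$. The constant is sharp: for the shrinking spheres $u=\frac\kappa2|x|^2+n\kappa t$ there is equality in the limit $u(x_2,t)\downarrow u(x_1,t)$, and $|x_0-x_1|\,|x_0-x_2|$ is then the power of the point $x_0$ with respect to the sphere through $x_1$. The theorem bounds the second difference quotient of $u$ on every triple on which $u$ is not monotone. In particular:

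\begin{Cor}	\label{c:segment}
On every line segment $I$ and at every time, either $u$ is monotone or $\osc_Iu\leq\kappa\,|I|^2$.
\end{Cor}

{\it The singular set.} We say that the levels are graphical in an open subset of space-time if there is a direction $e$ so that, for every $c$, the boundaries of $\{u>c\}$ and $\{u<c\}$ there are smooth mean curvature flows, possibly empty, that are graphs in the direction $e$ with slope at most one. If the level $c$ is not fat, then both boundaries are equal to it. A point with $t>0$ is {\it singular} if the levels are graphical in no neighborhood of it. The singular set is closed in $\{t>0\}$ and contains the singularities of all the levels.

\begin{Thm}	\label{t:alt}
Let $r>0$, $t_0\geq0$ and $Q=B_r(x_0)\times\{t>0:|t-t_0|<r^2\}$. At least one of the following holds, with constants that depend only on $n$ and $k$:
\begin{enumerate}
\item $|u-u(x_0,t_0)|\leq C\,\kappa\,r^2$ on $Q$.
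\item The levels are graphical in $Q$, with $|\nabla^kA|\leq C_k\min\{r,\sqrt t\}^{-k-1}$.
\end{enumerate}
In particular, if $(x_0,t_0)$ is a singular point, then for all $(x,t)$
\begin{align}	\label{e:C11}
	|u(x,t)-u(x_0,t_0)|\leq C\,\kappa\,\big(|x-x_0|^2+|t-t_0|\big)\, .
\end{align}
\end{Thm}

So near each point either the levels solve the equation classically, or $u$ is pointwise $C^{1,1}$ at the point, with $\nabla u=0$. This holds on critical and on fat levels, after any number of singularities of any kind.

{\it The first singular time.} More is true in the setting of \cite{CM4}, which in any dimension is:
\begin{enumerate}
\item[($\star$)] $\Sigma=\{u_0=0\}$ is compact and nonempty, $\nabla u_0\neq0$ on $\Sigma$, and $\Sigma_t$, $0\leq t<T$, is the maximal smooth mean curvature flow of $\Sigma$.
\end{enumerate}
A singularity of $\Sigma_t$ is a point $(x_*,T)$ near which the curvature of $\Sigma_t$ is unbounded. It is {\it generic} if some tangent flow there is a round $S^k\times\RR^{n-k}$, $1\leq k\leq n$, of multiplicity one.

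\begin{Thm}	\label{t:twice}
Assume ($\star$). At every non-generic singularity $(x_*,T)$ of $\Sigma_t$,
\begin{align}
	u(x,t)=o\big(|x-x_*|^2+|t-T|\big)\, .\notag
\end{align}
Thus $u$ is twice differentiable in space and differentiable in time there, and $\nabla u$, $\Hess_u$ and $u_t$ vanish.
\end{Thm}

The tangent flows here may be singular, may have higher multiplicity, and need not be unique. For $n=2$ the decay is proven in \cite{CM4} along the level, with a rate. It reflects the instability of non-generic shrinkers, \cite{CM1}, which was also used to separate nearby flows in \cite{CMS}, for entropy at most two. We do not obtain a rate, we obtain only \eqr{e:C11} at generic singularities, and we do not bound the full Hessian at the smooth points of $\Sigma_t$.

{\it Optimality.} Theorem~\ref{t:alt} says nothing about the spacing of the levels where they are graphical. In general, the spacing is no better than the Lipschitz bound says.

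\begin{Thm}	\label{t:example}
For each $n\geq2$ there are $u_0$ and $t_0>0$ so that $u(\cdot,t)$ fails to be differentiable at some point for almost every $t\in(0,t_0)$.
\end{Thm}

So solutions are not $C^1$, and \eqr{e:secant} is false without a condition on $x_2$. By \eqr{e:C11}, differentiability can fail only off the singular set. The example uses the fattening of a wide double cone, cf. \cite{ACI}, on a critical level of $u_0$.

{\it The method.} Theorem~\ref{t:secant} is an avoidance principle for three flows. The usual one says that the distance between two flows does not decrease. Here we cut three flows with a line, and show that the minimum of $|x_0-x_1|\,|x_0-x_2|$ over lines does not decrease. At a minimizing line, the three tangent planes are tangent to concentric spheres. We vary the line by a translation and by a rotation about their center. One positive combination of the two second variations produces the mean curvature operator at all three points, and in it the lower order terms cancel exactly.

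Maximum principles in several points go back to work on convexity, e.g. \cite{K,GGIS}. The closest to ours is the noncollapsing estimate of Andrews, \cite{A}, cf. \cite{W1,SW}. As Andrews, Langford and McCoy observed, \cite{ALM}, it holds with any positive Jacobi field in place of $H$. For the Jacobi field $|\nabla u|^{-1}$ this is the limit $x_0\to x_1$ of \eqr{e:secant}. That limit sees one level at a time, and it says nothing at a point where $\nabla u=0$. The secant estimate compares levels at a finite distance, and this is what controls $u$ at the singular points. Theorem~\ref{t:alt} follows from it by elementary convexity and the interior estimates of \cite{EH}.

Theorem~\ref{t:twice} is proven in two parts. We first show that the tangential Hessian tends to zero at a non-generic singularity. If not, a barrier built from $|\nabla u|$ moves its nearly maximal values out to the parabolic scale, where the strong maximum principle finds a cylinder. This makes the levels flat at the scale of $|\nabla u|$, but still allows several parallel sheets. In the second part we return to the three flows. When one of them is nearly flat, the rotation is not needed and the inequality has room to spare. This improves the constant in \eqr{e:secant} to any $\epsilon>0$ near the singularity.

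\section{Preliminaries}	\label{s:prelim}

This section sets up the smooth flows on which all the maximum principles are run, and states the known results that we use. We write $\cP_r(y,t)=B_r(y)\times(t-r^2,t]$. We use freely the comparison principle for \eqr{e:lse}, and that $\psi\circ u$ is a solution for every continuous $\psi$; see \cite{ES,G}.

\subsection{The approximating flows}

For $0<\eta<1$, let $u^\eta$ be the bounded solution of
\begin{align}
	u^\eta_t=\Big(\delta_{ij}-\frac{u^\eta_iu^\eta_j}{\eta^2+|\nabla u^\eta|^2}\Big)\,u^\eta_{ij}\, ,\qquad u^\eta(\cdot,0)=u_0\, .\notag
\end{align}
By \cite[Section 4]{ES}, $u^\eta$ is smooth, $|\nabla u^\eta|\leq\sup|\nabla u_0|$, and $u^\eta\to u$ locally uniformly as $\eta\to0$. The barriers $Ce^{t\pm x_i}$ show that $u^\eta$ tends to a constant at spatial infinity, uniformly on bounded time intervals. Set $N=n+2$, write $y=(x,z)\in\RR^N$, and let
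\begin{align}
	w(y,t)=u^\eta(x,t)-\eta\,z\, .\notag
\end{align}
Then $w$ is a smooth solution of \eqr{e:lse} in $\RR^N$, its Hessian at $t=0$ is bounded by $\kappa$, and $\eta\leq|\nabla w|\leq L:=1+\sup|\nabla u_0|$. Its levels are entire graphs that move by mean curvature. On them we set
\begin{align}
	g=|\nabla w|\, ,\qquad\nn=\nabla w/g\, ,\qquad v=1/g\, ,\qquad f=g\,|A|\, .\notag
\end{align}
So $f$ is the norm of the tangential Hessian of $w$, and $|w_t|\leq\sqrt{n+1}\,f$.

\subsection{Jacobi fields}

The function $v$ is a multiple of the $z$-component of $\nn$, so it solves the Jacobi equation $(\partial_t-\Delta-|A|^2)\,v=0$ along each level. The function $|A|$ is a subsolution of this equation where it is positive. With $\cL=\Delta-2\langle\nabla\log g,\nabla\,\cdot\,\rangle$, all derivatives being along the level,
\begin{align}	\label{e:fg}
	(\partial_t-\cL)\,f^2=-2\,|\nabla(gA)|^2\, ,\qquad(\partial_t-\cL)\,g=-\frac{f^2}g\, .
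\end{align}
The first is Huisken's computation for $|A|^2/H^2$, \cite{H}, with $v$ in place of $H$, as in \cite[Section 3]{CM4}. The second is the Jacobi equation. By Kato's inequality, $(\partial_t-\cL)f\leq0$ where $f>0$.

\subsection{Known results}	\label{ss:known}

The flows in (A)--(C) are smooth and properly embedded.
\begin{enumerate}
\item[(A)] If $\langle\nn,e\rangle\geq\frac12$ on $\cP_{2r}$ for a unit vector $e$, or if $|A|\leq1/r$ there, then $|\nabla^kA|\leq C_k\,r^{-k-1}$ on $\cP_r$; \cite[Theorems 3.1 and 3.4]{EH}.
\item[(B)] There are $\epsilon_W>0$ and $C$ so that, if all Gaussian density ratios centered in $\cP_{2r}$ at scales up to $2r$ are at most $1+\epsilon_W$, then $|A|\leq C/r$ on $\cP_r$; \cite{W3}. These ratios are monotone in the scale, \cite{H}.
\item[(C)] A sequence of flows with uniformly bounded area ratios has a subsequence that converges as measures at every time. At almost every time the limit is an integral varifold with absolutely continuous first variation; \cite[Section 7]{I1}.
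\item[(D)] A tangent flow is $\sqrt{-t}\,S$ for $t<0$, where $S$ is an integral varifold with polynomial volume growth and $\int\big(\dv_SY-\frac12\langle y,Y\rangle\big)e^{-|y|^2/4}\,dS=0$ for all smooth vector fields $Y$ that grow polynomially with their gradient; \cite{H,I2}.
\item[(E)] A smooth connected properly embedded shrinker with polynomial volume growth and $H>0$ is a sphere $S^k$ of radius $\sqrt{2k}$, $k\geq1$, times a Euclidean factor; \cite[Theorem 10.1]{CM1}.
\end{enumerate}

\section{The secant estimate}	\label{s:secant}

A {\it triple} is three distinct points $y_0,y_1,y_2$ on a line, in this order. We always write $\omega$ for the unit vector from $y_0$ to $y_2$, and
\begin{align}
	r_i=|y_i-y_0|\, ,\qquad m=r_1+r_2\, ,\qquad d=r_2-r_1\, .\notag
\end{align}

\subsection{Varying the line}	\label{ss:vary}

Suppose that three smooth flows pass through $y_0,y_1,y_2$, transversally to the line. Choose coordinates $(x',\zeta)\in\RR^{N-1}\times\RR$ with $y_i=(0,r_i)$. Near $y_i$ the $i$-th flow is a graph $\zeta=h_i(x',t)$, and at $x'=0$
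\begin{align}	\label{e:graph}
	\partial_th_i=\Tr\big(P(p_i)\,\nabla^2h_i\big)\, ,\qquad p_i=\nabla h_i\, ,\qquad P(p)=(I+p\otimes p)^{-1}\, .
\end{align}
Given a unit vector $e\in\RR^{N-1}$ and numbers $\alpha,\beta$, consider the lines
\begin{align}
	\ell_s=\big\{\big(s\,(\alpha+\beta\zeta)\,e,\zeta\big):\zeta\in\RR\big\}\, .\notag
\end{align}
Let $\zeta_i(s)$ be the height at which $\ell_s$ meets the $i$-th graph. The distance from the point on the zeroth graph to the one on the $i$-th is $R_i=(\zeta_i-\zeta_0)(1+s^2\beta^2)^{1/2}$. Set $\xi_i=\alpha+\beta r_i$ and $q_i=\langle p_i,e\rangle$. Differentiating $\zeta_i=h_i(s(\alpha+\beta\zeta_i)e)$ gives, at $s=0$,
\begin{align}	\label{e:vary}
\begin{aligned}
	\zeta_i'&=q_i\,\xi_i\, , &\zeta_i''&=\xi_i^2\,\partial_e^2h_i+2\beta\,q_i^2\,\xi_i\, ,\\
	R_i'&=\zeta_i'-\zeta_0'\, ,\qquad &R_i''&=\zeta_i''-\zeta_0''+\beta^2\,r_i\, .
\end{aligned}
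\end{align}
Sums over $i$ below run over $i=1,2$.

\begin{Lem}	\label{l:three}
{\it Three flows.} If $F=\log R_1+\log R_2$ has a local minimum among lines at the $\zeta$-axis, then $\partial_tF\geq0$ there.
\end{Lem}

\begin{proof}
By \eqr{e:vary}, $F'=\alpha\sum(q_i-q_0)/r_i+\beta\,(q_1+q_2)$. This vanishes for all $e,\alpha,\beta$, so
\begin{align}
	p_2=-p_1\, ,\qquad p_0=\frac dm\,p_1\, .\notag
\end{align}
Next, with $E(e,\alpha,\beta)=\sum\big(\xi_i^2\,\partial_e^2h_i-\xi_0^2\,\partial_e^2h_0\big)/r_i$,
\begin{align}	\label{e:F2}
	0\leq F''=E(e,\alpha,\beta)+2\beta^2+2\beta\sum\frac{q_i^2\xi_i-q_0^2\xi_0}{r_i}-\sum\Big(\frac{R_i'}{r_i}\Big)^2\, .
\end{align}
Fix $e$ with $p_1=p\,e$, $p\geq0$. For a unit vector $e'\perp e$, \eqr{e:F2} gives $E(e',1,0)\geq0$. In the direction $e$ we use two variations.

{\it Translation.} For $(\alpha,\beta)=(1,0)$ we have $R_1'/r_1=2p/m=-R_2'/r_2$. So $E(e,1,0)\geq8p^2/m^2$.

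{\it Rotation.} For $(\alpha,\beta)=(1,-2/m)$ we have $\xi_0=1$ and $\xi_1=d/m=-\xi_2$. So $R_1'=R_2'=0$. The two terms of the middle sum in \eqr{e:F2} are $\pm2p^2d/m^2$, and they cancel. So $E(e,1,-2/m)\geq-8/m^2$.

It follows that
\begin{align}
	0\leq E(e,1,0)+p^2E(e,1,-2/m)=\sum\frac{(1+|p_0|^2)\,\partial_e^2h_i-(1+p^2)\,\partial_e^2h_0}{r_i}\, .\notag
\end{align}
Divide by $(1+p^2)(1+|p_0|^2)$, and add $E(e',1,0)$ over an orthonormal basis of $e^\perp$. By \eqr{e:graph}, the result is $0\leq\sum(\partial_th_i-\partial_th_0)/r_i=\partial_tF$.
\end{proof}

\subsection{Extremal triples}

Fix $c\in\RR$ and $\sigma>0$. A triple is {\it admissible} at time $t$ if $w(y_1,t)=c$ and $w(y_2,t)\geq c+\sigma$. Let $\phi=\phi(r_1,r_2,y_0,t)$ be smooth and positive, with $\phi_i=\partial\phi/\partial r_i>0$, and set
\begin{align}
	\Phi=w(y_0,t)-c-\phi\, .\notag
\end{align}

\begin{Lem}	\label{l:ext}
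If a triple maximizes $\Phi$ among the admissible triples at time $t$, then $\partial_\omega w\neq0$ at $y_1$ and $y_2$, and
\begin{align}	\label{e:slide}
	\partial_\omega w(y_0)=-\phi_1-\phi_2+\langle\nabla_{y_0}\phi,\omega\rangle\, .
\end{align}
\end{Lem}

\begin{proof}
Sliding $y_0$ along the line gives \eqr{e:slide}. The triples form a manifold with coordinates $(y_1,y_2,r_1)$, on which $w(y_1)$ and $w(y_2)$ have independent differentials. So there are Lagrange multipliers with $d\Phi=\sum\mu_i\,d(w(y_i))$. Sliding $y_i$ along the line gives $-\phi_i=\mu_i\,\partial_\omega w(y_i)$, and $\phi_i\neq0$.
\end{proof}

If the right side of \eqr{e:slide} is not zero, then the levels through $y_0,y_1,y_2$ are transversal to the line, and Section~\ref{ss:vary} applies to them. Nearby lines cut them in admissible triples with the same values of $w$. So $F=\log\phi$ has a local minimum among lines. If the triple also maximizes $\Phi$ over slightly earlier times, then $\partial_tF\leq0$.

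\begin{Pro}	\label{p:secant}
For every triple and every $t\geq0$, if $w(y_2,t)>w(y_1,t)$, then $w(y_0,t)-w(y_1,t)\leq\frac\kappa2\,r_1r_2$. The same holds for $-w$.
\end{Pro}

\begin{proof}
Let $\phi=\frac\kappa2\,e^{\sigma t}\,r_1r_2$. Since $c$ and $\sigma$ are arbitrary, it suffices to show that $\Phi<\sigma$ on admissible triples. At $t=0$, the bound for the Hessian bounds the second divided difference:
\begin{align}
	\frac{w(y_0)-w(y_1)}{r_1}+\frac{w(y_2)-w(y_1)}d\leq\frac\kappa2\,r_2\, .\notag
\end{align}
So $\Phi\leq0$ at $t=0$.

For each $t'$, the set of admissible triples at times $t\leq t'$ with $\Phi\geq\sigma$ is compact. Indeed, $r_1,d\geq\sigma/L$ and $r_2\leq2L/\kappa$, since $|\nabla w|\leq L$. The $z$-coordinate of $y_1$ is bounded, since $u^\eta$ is. Its $x$-coordinate is bounded since, for large $|x|$, $w$ is within $\sigma/4$ of an affine function, while $w(y_0)$ and $w(y_2)$ both exceed $w(y_1)$ by at least $\sigma$.

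If this set is not empty, then $\Phi$ has a maximum on it, at a positive time. There $\partial_t\log\phi\leq0$ and $\log\phi$ is minimal among lines. But Lemma~\ref{l:three} gives $\partial_t\log\phi\geq\sigma$, a contradiction. The proof for $-w$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:secant}]
Apply Proposition~\ref{p:secant} to $y_i=(x_i,0)$ and let $\eta\to0$.
\end{proof}

Letting $y_0\to y_1$ recovers the noncollapsing estimate of \cite{A,ALM}.

\begin{Cor}	\label{c:balls}
The two open balls of radius $g(y,t)/\kappa$ that are tangent at $y$ to the level of $w(\cdot,t)$ through $y$ do not meet this level. So $f\leq\sqrt{n+1}\,\kappa$, and $u$ is Lipschitz in time with constant $(n+1)\kappa$.
\end{Cor}

\begin{proof}
If $w(y_2)>w(y)$, then taking $y_1=y$ and $y_0\to y$ gives $-\langle\nabla w(y),y_2-y\rangle\leq\frac\kappa2|y_2-y|^2$. So $w\leq w(y)$ on one of the balls, strictly since $w$ has no critical points. The other ball comes from $-w$. Hence the principal curvatures are at most $\kappa/g$ in absolute value.
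\end{proof}

\section{The singular set}	\label{s:sing}

We now prove Corollary~\ref{c:segment} and Theorem~\ref{t:alt}. Apart from (A), we use only the secant estimate and the bound for the time derivative.

\begin{proof}[Proof of Corollary~\ref{c:segment}]
Suppose that $u$ is not monotone on $I$. After changing the sign of $u$, there are $s_0<s_1<s_2$ in $I$ with $u(s_1)<\min\{u(s_0),u(s_2)\}$, and we may take $s_1$ to minimize $u$ on $[s_0,s_2]$. Theorem~\ref{t:secant}, applied to $(s,s_1,s_2)$ for $s<s_1$ and to $(s,s_1,s_0)$ for $s>s_1$, gives $u\leq u(s_1)+\frac\kappa2|I|^2$ on $I$. For $s<s_0$, the theorem for $-u$, applied to $(s,s_0,s_1)$, gives $u(s)\geq u(s_0)-\frac\kappa2|I|^2$. The case $s>s_2$ is symmetric. So $u\geq u(s_1)-\frac\kappa2|I|^2$ on $I$.
\end{proof}

The same proof applies to $w$. The next lemma says that a function with this property and large oscillation has a preferred direction.

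\begin{Lem}	\label{l:slab}
Let $\varphi$ be continuous on $\overline B_{24r}\subset\RR^{n+1}$, and suppose that on each segment it is monotone or has oscillation at most $b>0$. If $K=\osc_{B_r}\varphi>(2n+4)\,b$, then there is a unit vector $e$ so that
\begin{align}
	\varphi(x+18r\omega)-\varphi(x-18r\omega)>K-(2n+4)\,b\notag
\end{align}
whenever $|x|\leq6r$, $|\omega|\leq1$ and $\langle\omega,e\rangle\geq\frac12$.
\end{Lem}

\begin{proof}
If $\varphi\geq\lambda$ at the ends of a segment, then $\varphi\geq\lambda-b$ on it. By Carath\'eodory's theorem, $\varphi\geq\lambda-(n+1)b$ on the convex hull of $\{\varphi\geq\lambda\}$. The same holds for $-\varphi$.

Let $x^-$ and $x^+$ be minimum and maximum points of $\varphi$ on $\overline B_r$, and set $\lambda^-=\varphi(x^-)+(n+2)b$ and $\lambda^+=\varphi(x^+)-(n+2)b$. A hyperplane separates $x^-$ from the convex hull of $\{\varphi\geq\lambda^-\}$. So there is a unit vector $e$ with $\varphi<\lambda^-$ where $\langle x,e\rangle\leq-r$. Likewise, there is a unit vector $e'$ with $\varphi>\lambda^+$ where $\langle x,e'\rangle\geq r$. These two subsets of $\overline B_{24r}$ are disjoint, since $\lambda^-<\lambda^+$. Testing the point of $\partial B_{24r}$ in the direction of $e'-e$ gives $|e'-e|<\frac1{12}$. So $\varphi>\lambda^+$ where $\langle x,e\rangle\geq3r$. The lemma follows, since $\pm\langle x\pm18r\omega,e\rangle\geq3r$.
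\end{proof}

\begin{Lem}	\label{l:graphs}
There is $C_0=C_0(n)$ so that, if $\osc_{B_r(x_0)}u(\cdot,t_0)>C_0\,\kappa\,r^2$, then there is a unit vector $e\in\RR^{n+1}$ with the following property. For $\eta$ small and $|t-t_0|\leq36r^2$, we have $\langle\nn,e\rangle\geq\sqrt3/2$ on $B_{6r}(x_0)\times\RR$.
\end{Lem}

\begin{proof}
Apply Lemma~\ref{l:slab} to $u(\cdot,t_0)$, with $b=\kappa(48r)^2$. Let $y\in B_{6r}(x_0)\times\RR$, and let $\omega\in\RR^N$ be a unit vector with $\langle\omega,e\rangle\geq\frac12$. By the time Lipschitz bound and the convergence $u^\eta\to u$, if $C_0$ is large and $\eta$ is small, then $w(y+18r\omega,t)-w(y-18r\omega,t)>b$. By Corollary~\ref{c:segment} for $w$, it is nondecreasing on this segment. So $\langle\nabla w(y,t),\omega\rangle\geq0$ for all $\omega$ within $60^\circ$ of $e$, and $\nn$ is within $30^\circ$ of $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:alt}]
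If $\osc_{B_r(x_0)}u(\cdot,t_0)\leq C_0\kappa r^2$, then (1) follows from the time Lipschitz bound. Otherwise, by Lemma~\ref{l:graphs} and (A), in a neighborhood of $Q\times\RR$ all levels of $w$ are graphs in the direction $e$, with slope less than one and with the estimates in (2). Fix $c$, and let $c_j\downarrow c$. As $\eta\to0$ along a subsequence, $\{w>c_j\}$ converges there to an open set $E_j$ that is bounded by a smooth flow with the same properties, and
\begin{align}
	\{u>c_j\}\times\RR\subset E_j\subset\{u\geq c_j\}\times\RR\, .\notag
\end{align}
The $E_j$ increase to $\{u>c\}\times\RR$, and their boundaries converge smoothly by the uniform estimates. This gives (2) for $\{u>c\}$, and $\{u<c\}$ is symmetric. At a singular point (2) fails for every $r$, which gives \eqr{e:C11}.
\end{proof}

\section{The tangential part}	\label{s:tang}

In this section and the next, ($\star$) holds and $(x_*,T)$ is a singularity of $\Sigma_t$. We translate so that $x_*=0$. Set
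\begin{align}
	f^*=\limsup f(y,t)\qquad\text{as }y\to0,\ t\to T\text{ with }t\leq T,\text{ and }\eta\to0\, ,\notag
\end{align}
after the normalization below. It is finite by Corollary~\ref{c:balls}. We show here that $f^*=0$ at non-generic singularities.

\subsection{The levels near $\Sigma_t$}

Theorem~\ref{t:twice} involves only the values of $u$ near $0$. So we may replace $u$ by $\psi\circ u$, where $\psi$ is smooth, nondecreasing, the identity near $0$, and locally constant outside a small interval of regular values of $u_0$. Then almost all levels of $u_0$ have area ratios bounded by a fixed constant. By the coarea formula, the area of a level of $w(\cdot,0)$ in a ball of radius $R$ is at most $CR^{n+1}+\eta^{-1}\cdot2\eta R\cdot CR^n$. By monotonicity, the levels of $w$ have area ratios that are bounded independently of $\eta$ and $t$.

\begin{Lem}	\label{l:conv}
For $0<t<T$, the levels $\{w=c\}$ converge to $\Sigma_t\times\RR$ as $(\eta,c)\to0$, smoothly and with multiplicity one on compact subsets of space-time.
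\end{Lem}

\begin{proof}
For $t<T$, we have $\{u(\cdot,t)=0\}=\Sigma_t$, and $u$ is smooth with $\nabla u\neq0$ near $\Sigma_t$; see \cite[Section 2.1]{CM4}, where the dimension plays no role. So the levels converge as sets. The oscillation of $u$ on small balls centered on $\Sigma_t$ is of the order of the radius, so Lemma~\ref{l:graphs} and (A) apply.
\end{proof}

The next estimate is the analog of the local curvature estimate of Haslhofer and Kleiner, \cite{HK}, with $v$ in place of $H$. It is proven in Appendix~\ref{a:curv}.

\begin{Pro}	\label{p:curv}
There are $c_0>0$ and $C_k$, independent of $\eta$, with the following property. If $Y=(y,t)$ has $T/2\leq t\leq T$, then in $\cP_{c_0g(Y)}(Y)$ the level of $w$ through $Y$ is a single graph over its tangent plane at $Y$, and $|\nabla^kA|\leq C_k\,g(Y)^{-k-1}$.
\end{Pro}

\subsection{The barrier}

The points where $f$ is close to $f^*$ could a priori occur only at scales far below their distance to the singularity. The second equation in \eqr{e:fg} rules this out.

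Suppose that $f^*>0$. Choose $\eta_j\to0$ and $Y_j\to(0,T)$, at times $t_j\leq T$, with $f(Y_j)\to f^*$. Let $W^j$ be the level of $w$ through $Y_j$. By Lemma~\ref{l:conv}, $W^j_t\to\Sigma_t\times\RR$ for $0<t<T$.

\begin{Lem}	\label{l:barrier}
There is $c_1>0$ with the following property. Given $0<\theta<\min\{1,f^*/6\}$, if $\rho$ is small and then $j$ is large, there is a point $Z=(y,t)$ of $W^j$ with $t\leq T$ and
\begin{align}
	|y|^2+T-t\leq\rho^2\, ,\qquad f(Z)\geq f^*-3\theta\, ,\qquad g(Z)\geq c_1\,\rho\, .\notag
\end{align}
\end{Lem}

\begin{proof}
Let $c_1\leq1$ and $\chi=(|y|^2+T-t)/\rho^2$. For $\rho$ small and $j$ large, $f\leq f^*+\theta$ on $\{\chi\leq1,\ t\leq T\}$. Let $Z$ be a maximum point of
\begin{align}
	\Psi=f+\theta\min\Big\{\frac g{c_1\rho},1\Big\}-4\theta\chi\qquad\text{on }W^j\cap\{\chi\leq1,\ t\leq t_j\}\, .\notag
\end{align}
For $j$ large, $\Psi(Y_j)>f^*-2\theta$, while $\Psi\leq f^*-2\theta$ where $\chi=1$. So $\chi(Z)<1$ and $f(Z)\geq f^*-3\theta\geq f^*/2$.

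Suppose that $g(Z)<c_1\rho$. Since $f=g|A|$, the equation $\nabla\Psi=0$ at $Z$ reads
\begin{align}
	\Big(f+\frac{\theta g}{c_1\rho}\Big)\nabla\log g=4\theta\,\nabla\chi-g\,\nabla|A|\, .\notag
\end{align}
By Proposition~\ref{p:curv}, this gives $|\nabla\log g|\leq C/g$, with $C$ independent of $\theta$, $\rho$, $c_1$ and $j$. Hence $|(\partial_t-\cL)\chi|\leq C/(g\rho)$ at $Z$. By \eqr{e:fg},
\begin{align}
	0\leq(\partial_t-\cL)\Psi\leq\frac\theta{g\rho}\Big(C-\frac{(f^*)^2}{4c_1}\Big)\, .\notag
\end{align}
This is false if $c_1$ is small.
\end{proof}

\subsection{The cylinder}

\begin{Pro}	\label{p:cyl}
If $f^*>0$, then the singularity is generic.
\end{Pro}

\begin{proof}
{\it Step 1: the blowup.} Apply Lemma~\ref{l:barrier} with $\theta_i\to0$, $\rho_i\to0$ and $j=j(i)$, to get points $Z_i$. Let $\lambda_i=g(Z_i)\geq c_1\rho_i$. Then $\lambda_i\to0$, since otherwise Proposition~\ref{p:curv} and Lemma~\ref{l:conv} would bound the curvature of $\Sigma_t$ near $(0,T)$. By Lemma~\ref{l:conv}, we may take $j(i)$ so large that the rescalings of $W^{j(i)}$ and of $\Sigma_t\times\RR$ about $(0,T)$, at scales between $c_1\rho_i$ and $1$, have the same limits at negative times.

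Rescale by $\lambda_i$, and rescale $w$ by $\lambda_i^{-2}$, so that $f$ is unchanged. Write $f_i$ and $v_i$ for $f$ and $v$ on the rescaled flows. After passing to a subsequence, these flows converge for $t<0$ to $\sqrt{-t}\,\hat S$, where $\hat S=S\times\RR$ and $\sqrt{-t}\,S$ is a tangent flow of $\Sigma_t$. By the definition of $f^*$, $f_i\leq f^*+o(1)$ on compact subsets of $\{t\leq0\}$.

Call a point $Z$ with $t(Z)\leq0$ {\it extremal} if it is a limit of points of the rescaled flows at which $f_i\to f^*$ and $v_i$ has a limit $v(Z)\in(0,\infty)$. The rescaled $Z_i$ are bounded and $v_i(Z_i)=1$, so we may assume that there is an extremal point.

{\it Step 2: the strong maximum principle.} Let $Z$ be extremal, and let $U(Z)$ be the part of $\cP_{c_2/v(Z)}(Z)$ with $t<t(Z)$. By Proposition~\ref{p:curv}, if $c_2>0$ is small, independently of $Z$, then in $U(Z)$ the flows converge smoothly to a single sheet with $|A|>0$. The functions $(f^*+o(1))\,v_i-|A|$ are nonnegative supersolutions of the Jacobi equation, and they tend to zero at points converging to $Z$. By the weak Harnack inequality for them, and the Harnack inequality for $v_i$, \cite{Li}, $v_i$ converges smoothly in $U(Z)$ to
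\begin{align}
	v=|A|/f^*\, .\notag
\end{align}
So every point of the sheet in $U(Z)$ is extremal.

By \eqr{e:fg}, $A/v$ is parallel on the sheet. The Codazzi equation then gives $v_kA_{lm}=v_lA_{km}$. If $A$ has rank one, then $|A|=|H|$. If not, then $\nabla v=0$ and $\nabla A=0$, so the sheet is part of a round sphere or cylinder, \cite[Theorem 4]{La}. In both cases $0<|A|\leq|H|$.

{\it Step 3: completeness.} Let $\Gamma$ be the set of $y$ in the support of $\hat S$ so that $(\sqrt{-t}\,y,t)\in U(Z)$ for some $t$ and some extremal $Z$. On $\Gamma$, $\hat S$ is smooth with multiplicity one and $0<|H|\leq|y|/2$. By Step 2, the point $(\sqrt{-t}\,y,t)$ is itself extremal, with $v\leq|y|/(2f^*\sqrt{-t})$. So $\Gamma$ contains all points of the support within distance $2c_2f^*/|y|$ of $y$. Thus $\Gamma$ is open and closed in the support. By (E), a component of $\Gamma$ is $\{\varrho=\sqrt{2k}\}$, where $\varrho$ is the length of the projection to some $\RR^{k+1}$.

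{\it Step 4: nothing else.} The parts of $\hat S$ inside and outside this cylinder are disjoint from a neighborhood of it, so each satisfies the identity in (D). For the inside part take $Y=\varrho\nabla\varrho$; the integrand is at least $k-\varrho^2/2>0$. For the outside part take $Y=\nabla\varrho$; the integrand is at most $k/\varrho-\varrho/2<0$. So both parts are empty. Hence $\hat S$, and so $S$, is a round sphere or cylinder of multiplicity one.
\end{proof}

\section{The flat part}	\label{s:flat}

When $f^*=0$, the levels are flat at the scale $g$. This does not yet force $u$ to vanish to second order, as the solution $u=x_{n+1}^2$ shows. To exclude parallel sheets, we improve the secant estimate by letting its constant depend on the size of the triple.

\begin{Pro}	\label{p:flat}
If $f^*=0$, then for every $\epsilon>0$ there is $r_0>0$ so that Theorem~\ref{t:secant} holds for $u$ and $-u$, with $30\epsilon$ in place of $\kappa$, for triples in $B_{r_0}$ and $T-r_0^2\leq t\leq T$.
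\end{Pro}

The idea is to use only a near translation of the line, whose second variation has a strict gain. It gives the wrong operator at $y_0$, but the level through $y_0$ is nearly flat. This is in the spirit of the reflection method of \cite{ChG}. The localization is by a weight, as in the two-point estimate of \cite{BN}.

\subsection{The weight}

In this section $C$ depends only on $n$. Let $\gamma\in(0,\frac1{10})$ and $\delta/\epsilon$ be small constants, depending only on $n$, to be fixed in the proof. Since $f^*=0$, there is $\rho\in(0,\sqrt T)$ so that $f\leq\delta$ for $|y|\leq\rho$, $T-\rho^2\leq t\leq T$ and small $\eta$. Fix $K\geq0$ with $\epsilon\,e^K\geq\kappa$. For $t_1\in(T-\rho^2,T)$ and $\Lambda>1$, let
\begin{gather}
	\chi(y,t)=\frac{K|y|^2}{\rho^2}+\frac{t-t_1}{T-t_1}\, ,\qquad\vartheta(m)=\epsilon+(\Lambda m)^\gamma\, ,\notag\\
	\phi=r_1\,r_2\,\vartheta(m)\,e^{\chi(y_0,t)}\, .\notag
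\end{gather}
Let $b=1+\sup_{|y|\leq\rho}\big(|\nabla\chi|+|\nabla^2\chi|^{1/2}\big)$, which does not depend on $t_1$ or $\Lambda$.

\begin{Lem}	\label{l:flat}
If $t_1$ is close to $T$, and then $\Lambda$ is large and $|c|$ and $\eta$ are small, then $\Phi\leq0$ on all admissible triples, for all $\sigma>0$ and $t\in[t_1,T]$.
\end{Lem}

\begin{proof}
Suppose not. By Proposition~\ref{p:secant}, $\Phi>0$ forces $|y_0|<\rho$ and $(\Lambda m)^\gamma<\kappa$. So $\Phi$ attains a positive maximum, at a triple with $m$ as small as we like. We assume that $mb\leq\frac12$.

{\it Step 1: the first derivatives.} Use the coordinates of Section~\ref{ss:vary}, and write $\nabla'$ for the gradient in $x'$. Set
\begin{align}
	F_i=\frac1{r_i}+\frac{\vartheta'}\vartheta\, ,\qquad D=F_1+F_2-\partial_\zeta\chi\, .\notag
\end{align}
Since $0<m\vartheta'/\vartheta<\gamma$, we have $1\leq r_iF_i\leq2$ and $m/(2r_1r_2)\leq D\leq C/r_1$. By \eqr{e:slide}, $|\partial_\omega w(y_0)|=\phi D\geq\epsilon m/2$. So all three levels are transversal to the line, and $F=\log\phi$ has a local minimum among lines. With $J=(1+|p_0|^2)^{1/2}=g(y_0)/|\partial_\omega w(y_0)|$, we get
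\begin{align}	\label{e:J}
	\frac1{mJ}\geq\frac\epsilon{2\,g(y_0)}\, ,\qquad J\,|A|(y_0)\leq\frac{2\delta}{\epsilon\,m}\, .
\end{align}
By \eqr{e:vary}, the terms in $\beta$ and $\alpha$ of $F'=0$ give
\begin{align}	\label{e:first}
	r_1F_1\,p_1+r_2F_2\,p_2=0\, ,\qquad D\,p_0=F_1\,\frac d{r_2}\,p_1+\nabla'\chi\, ,
\end{align}
where we used the first equation in the second. Fix a unit vector $e$ with $p_1=p\,e$, $p\geq0$. Then
\begin{align}	\label{e:slopes}
\begin{aligned}
	p_2&=-(1-\tau_2)\,p\,e\, , &0&\leq\tau_2\leq\gamma\,d/m\, ,\\
	p_0&=(1-\tau_0)\,p\,e+O(r_1b)\, ,\qquad &0&\leq\tau_0\leq\min\{1,Cr_1/m\}\, .
\end{aligned}
\end{align}
Here $\tau_2=d\,\vartheta'/(\vartheta\,r_2F_2)$ and $\tau_0=(F_2-\partial_\zeta\chi+F_1r_1/r_2)/D$.

{\it Step 2: the variation.} Choose $\alpha$ and $\beta$ so that $\xi_i=(1+|p_i|^2)^{-1/2}$ for $i=1,2$, and set $S=p\,\xi_1<1$. By \eqr{e:slopes}, $0\leq\xi_2-\xi_1\leq C\gamma\,S^2\xi_1\,d/m$. So, for $\gamma$ small,
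\begin{align}	\label{e:beta}
	0\leq\beta\leq C\gamma\,\frac{S^2\xi_1}m\, ,\qquad\frac12\,\xi_1\leq\xi_0=\xi_1-\beta r_1\leq\xi_1\, .
\end{align}
Along this variation, $y_0'=\xi_0\,(e,q_0)$ is bounded by $C$, and $y_0''=(2\beta q_0\xi_0\,e,\zeta_0'')$. Since $\log\vartheta$ is concave, \eqr{e:vary} gives
\begin{align}
	0\leq F''\leq\sum F_i\,\xi_i^2\,\partial_e^2h_i-D\,\xi_0^2\,\partial_e^2h_0+\mathcal E-\sum\Big(\frac{R_i'}{r_i}\Big)^2+Cb^2\, ,\notag
\end{align}
where
\begin{align}
	\mathcal E=2\beta\Big(\sum F_i\,(q_i^2\xi_i-q_0^2\xi_0)+q_0^2\xi_0\,\partial_\zeta\chi+q_0\xi_0\,\partial_e\chi\Big)+\beta^2\sum r_iF_i\, .\notag
\end{align}
We have $R_1'-R_2'=q_1\xi_1-q_2\xi_2\geq S$, so $\sum(R_i'/r_i)^2\geq S^2/(2m^2)$. This is the gain. By \eqr{e:slopes} and \eqr{e:beta},
\begin{align}
	|q_i^2\xi_i-q_0^2\xi_0|\leq C\,\frac{r_i}m\,(1+p^2)\,\xi_1=\frac{C\,r_i}{m\,\xi_1}\, .\notag
\end{align}
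So the bracket in $\mathcal E$ is at most $C/(m\xi_1)$, and $\mathcal E\leq C\gamma\,S^2/m^2$.

For a unit vector $e'\perp e$ we use $(\alpha,\beta)=(1,0)$, which gives $0\leq\sum F_i\,\partial_{e'}^2h_i-D\,\partial_{e'}^2h_0+Cb^2$. Adding over an orthonormal basis, and using \eqr{e:graph} for $i=1,2$,
\begin{align}	\label{e:sum}
	\sum F_i\,\partial_th_i-D\,\Tr\big(B\,\nabla^2h_0\big)\geq\Big(\frac12-C\gamma\Big)\frac{S^2}{m^2}-Cb^2\, ,
\end{align}
where $B=I-(1-\xi_0^2)\,e\otimes e$.

{\it Step 3: the error at $y_0$.} We compare $B^{-1}$ with the metric $I+p_0\otimes p_0$. For a vector $V$, with $V_e=\langle V,e\rangle$, we have $\langle B^{-1}V,V\rangle\geq|V|^2+p^2V_e^2$. By \eqr{e:beta}, $|\xi_0^{-2}-1-p^2|\leq Cp^2r_1/m$. With \eqr{e:slopes}, this gives
\begin{align}
	\big||V|^2+\langle p_0,V\rangle^2-\langle B^{-1}V,V\rangle\big|&\leq C\Big(\frac{r_1}m\,p^2V_e^2+r_1b\,p\,|V_e|\,|V|+r_1^2b^2|V|^2\Big)\notag\\
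	&\leq C\,\frac{r_1}m\,\big(S^2+m^2b^2\big)\,\langle B^{-1}V,V\rangle\, .\notag
\end{align}
In the last step we used $p^2V_e^2\leq S^2(|V|^2+p^2V_e^2)$ and $p\,|V_e|\,|V|\leq CS\,(|V|^2+p^2V_e^2)$. So the eigenvalues of $B\,P(p_0)^{-1}$ are within $C(S^2+m^2b^2)\,r_1/m$ of $1$. Up to sign, $\nabla^2h_0$ is $J$ times the second fundamental form. Hence, by \eqr{e:J} and $D\leq C/r_1$,
\begin{align}
	D\,\big|\Tr\big(B\,\nabla^2h_0\big)-\partial_th_0\big|\leq C\,\frac\delta\epsilon\,\Big(\frac{S^2}{m^2}+b^2\Big)\, .\notag
\end{align}
Combining this with \eqr{e:sum}, for $\gamma$ and $\delta/\epsilon$ small,
\begin{align}
	\partial_tF=\sum F_i\,\partial_th_i-D\,\partial_th_0+\partial_t\chi\geq\frac1{T-t_1}-Cb^2\, .\notag
\end{align}
Fix $t_1$ so that this is positive. Then the maximum can occur only at $t=t_1$.

{\it Step 4: the starting time.} We have $\partial_\omega w(y_1)<0$. Otherwise it would be positive, by Lemma~\ref{l:ext}, and the level $c$ would meet the line between $y_0$ and $y_1$; moving $y_1$ there would increase $\Phi$. So the level $c$ meets the line at a point $y'$ strictly between $y_1$ and $y_2$. The second equation in \eqr{e:first} gives $d\,(1+p^2)^{1/2}\leq CmJ$. So, by \eqr{e:J},
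\begin{align}
	k':=\frac{2\,|\langle\nn(y_1),y'-y_1\rangle|}{|y'-y_1|^2}\geq\frac2{d\,(1+p^2)^{1/2}}\geq\frac\epsilon{C\,g(y_0)}\, .\notag
\end{align}
On the other hand, $|A|(y_0)\leq\delta/g(y_0)$ and $g\leq L$. So, for $\delta/\epsilon$ small,
\begin{align}	\label{e:gap}
	k'-|A|(y_0)\geq\frac\epsilon{2CL}\, .
\end{align}
Suppose that this happens for a sequence with $\Lambda\to\infty$ and $(c,\eta)\to0$. Then $m\to0$, so $w(y_0)\to0$ as well. By Lemma~\ref{l:conv}, the levels through $y_0$ and $y_1$ both converge smoothly to $\Sigma_{t_1}\times\RR$. Along a subsequence, $y_0$, $y_1$ and $y'$ converge to one point of it. Then $|A|(y_0)$ tends to the value of $|A|$ at this point, and $\limsup k'$ is at most this value. This contradicts \eqr{e:gap}.
\end{proof}

\subsection{Twice differentiability}

\begin{proof}[Proof of Proposition~\ref{p:flat}]
Fix $t_1$ and $\Lambda$ as in Lemma~\ref{l:flat}. Consider a triple $y_i=(x_i,0)$ in $B_{r_0}$, at a time in $[T-r_0^2,T]$. If $r_0$ and $\eta$ are small, then so is $c=w(y_1,t)$, since $u(0,T)=0$. Moreover $t\geq t_1$, $\vartheta\leq2\epsilon$ and $\chi\leq2$, so $\phi\leq15\,\epsilon\,r_1r_2$. Apply the lemma and let $\eta\to0$. The proof for $-u$ is the same.
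\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:twice}]
By Proposition~\ref{p:cyl}, $f^*=0$. Let $\epsilon>0$. In a backward neighborhood of $(0,T)$, Corollary~\ref{c:segment} holds with $30\epsilon$ in place of $\kappa$, by Proposition~\ref{p:flat}. There $u$ is also Lipschitz in time with constant $\epsilon$, since $|w_t|\leq\sqrt{n+1}\,f$.

Suppose that $\osc_{B_r}u(\cdot,T)>C\epsilon r^2$, with $r$ small and $C=C(n)$ large. As in Lemma~\ref{l:graphs}, Lemma~\ref{l:slab} then shows that, for $T-36r^2\leq t\leq T$, $u(\cdot,t)$ is nondecreasing on $B_{6r}$ in all directions within $60^\circ$ of a fixed $e$. So the normal of $\Sigma_t$ is within $30^\circ$ of $e$ there, and (A) bounds the curvature of $\Sigma_t$ near $(0,T)$. This is a contradiction. Hence $u(x,T)=o(|x|^2)$.

For $t\leq T$, the theorem now follows from the time Lipschitz bound. For $t\geq T$, comparison with shrinking spheres bounds $|u|$ on $B_r\times[T,T+r^2]$ by the supremum of $|u(\cdot,T)|$ on $B_{(2n+2)r}$.
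\end{proof}

\appendix

\section{The curvature estimate}	\label{a:curv}

We follow the blowup argument of \cite{HK}. There, multiplicity one comes from mean convexity. Here it comes from the Jacobi field and the constancy of the multiplicity on a plane.

\begin{proof}[Proof of Proposition~\ref{p:curv}]
For $Y$ at a time at least $T/4$, let $r(Y)$ be the largest $r\leq\sqrt T/10$ so that the level through $Y$ has $|A|\leq1/r$ in $\cP_r(Y)$. It suffices to show that $r(Y)\geq c\,g(Y)$ for $t\geq T/2$. Indeed, (A) then gives the derivative bounds. Any sheet that passes close to $y$ at time $t$ must cross the normal line at $y$, since it has bounded curvature and avoids the two balls of Corollary~\ref{c:balls}. It can do so only at $y$. So there is a single sheet at time $t$, and at slightly earlier times too, since the speed is bounded.

Suppose that $r(Y_j)/g(Y_j)\to0$, for some $\eta_j$ and points $Y_j$ at times in $[T/2,T]$. Then $r(Y_j)\to0$, since $g\leq L$. Choose $K_j\to\infty$ with $K_j\,r(Y_j)\to0$. If a point $Y'$ of the same level in $\cP_{K_jr(Y_j)}(Y_j)$ has $g(Y')\geq g(Y_j)/2$ and $r(Y')\leq r(Y_j)/4$, replace $Y_j$ by $Y'$. This lowers $r/g$. The process stops, since the level is smooth and the total displacement is small. Now move $Y_j$ to the origin and rescale so that $r(Y_j)=1$. We get flows $W^j_t$, defined for $t\leq0$ on longer and longer intervals, with bounded area ratios and $g(0,0)\to\infty$. On each compact set, for $j$ large, $r\geq\frac14$ wherever $g\geq g(0,0)/2$.

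Fix $t<0$ and set $R^2=8N|t|$. We claim that $W^j_t\cap B_R$ has a point $y_j$ with $v\leq2\,v(0,0)$. Indeed, $v$ is a positive supersolution of the heat equation, and $\chi(y,s)=1-\big(|y|^2+2(N-1)(s-t)\big)/R^2$ is a solution. If the claim failed, then $v\geq2\,v(0,0)\,\chi$ for $s\geq t$, which is false at the origin.

By Corollary~\ref{c:balls}, $W^j_t$ avoids two balls tangent at $y_j$ whose radii tend to infinity. So every limit of $W^j_t$ is supported in a hyperplane. Since $r(y_j,t)\geq\frac14$, the argument of the first paragraph shows that the limit has multiplicity one on a disk. Pass to a subsequence as in (C). For almost every $t$, the multiplicity on the hyperplane is an integer-valued function whose gradient is locally integrable, since this gradient is the first variation. So it is constant, and equal to one.

By monotonicity from such times, the Gaussian density ratios of $W^j$ are at most $1+o(1)$, uniformly for bounded centers and scales. By (B), $|A|\leq\frac12$ on $\cP_2(0,0)$ for $j$ large. This contradicts $r(Y_j)=1$.
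\end{proof}

\section{A solution that is not differentiable}	\label{a:example}

The initial function is positive on two drops that touch at a conical point. The drops retreat at a definite rate in $u$, and they leave behind a region where $u=0$.

\begin{proof}[Proof of Theorem~\ref{t:example}]
Write $x=(x',s)\in\RR^n\times\RR$ and $r=|x'|$. Let $K=2n+2$, and fix $\alpha>0$ with $3\alpha^2(3n+1)\leq K^{-2}$. Set
\begin{align}
	q=s^2-s^4-\alpha^2r^2\, ,\qquad u_0=\psi\circ q\, ,\notag
\end{align}
where $\psi$ is smooth, nondecreasing, the identity on $[-1,\infty)$ and constant on $(-\infty,-2]$. For a unit vector $\nu$, with components $\nu'$ and $\nu_s$, let $\Tr_\nu$ be the trace on $\nu^\perp$.

{\it Step 1: the drops.} Let $\mu=2(n-1)\alpha^2>0$. Then
\begin{align}
	\Tr_\nu\Hess_q=-\mu-2\alpha^2\nu_s^2+(2-12s^2)\,|\nu'|^2\, .\notag
\end{align}
This is at most $-\mu$ for all $\nu$ if $s^2\geq\frac16$. Where $q>0$ and $s^2<\frac16$, the vector $\nu=\nabla q/|\nabla q|$ has
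\begin{align}
	|\nu'|^2\leq\alpha^2\,\frac{1-s^2}{(1-2s^2)^2}\,\nu_s^2\leq\frac{\alpha^2\,\nu_s^2}{1-6s^2}\, ,\notag
\end{align}
so the same bound holds. Hence $(q-\mu t)_+$ is a supersolution of \eqr{e:lse}, and $u_+(\cdot,h)\leq(q-\mu h)_+$. Comparing the solutions $u_+(\cdot,t+h)$ and $(u(\cdot,t)-\mu h)_+$ gives, for $h>0$,
\begin{align}	\label{e:retreat}
	u(x,t)\geq u(x,t+h)+\mu h\qquad\text{whenever }u(x,t+h)>0\, .
\end{align}

{\it Step 2: the axis.} Let
\begin{align}
	f_1=3\alpha^2(r^2+3nt)-s^2\, ,\qquad f_2=r^2-Ks^2-t\, ,\notag
\end{align}
and let $O_t$ be the set where $\min\{f_1,f_2\}\leq0$ at time $t$. It contains the axis $\{r=0\}$. We have $O_0=\{s^2\geq3\alpha^2r^2\}$, and $q\geq\frac5{12}s^2$ on $O_0\cap\overline B_{1/2}$. So there is $t_0>0$ so that, for $t\leq t_0$, $u>0$ on $O_t\cap\partial B_{1/2}$ and at $(0,\frac14)$. We claim that $u\geq0$ on $O_t\cap B_{1/2}$ for $t\leq t_0$.

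If not, then for some $\sigma>0$ the set $\{u\leq-\sigma\}$ meets $O_t\cap\overline B_{1/2}$ for a first time $t>0$, at a point of $B_{1/2}$. By comparison with shrinking spheres, its points at time $t$ are limits of its points at earlier times. So $f_1,f_2\geq0$ on it in a backward neighborhood of the touching point, and some $f_i$ vanishes at this point. The indicator function of $\{u\leq-\sigma\}$ is a subsolution of \eqr{e:lse}, and $1+f_i$ touches it from above. Since $t>0$, we have $\nabla f_i\neq0$. So $\partial_tf_i\leq\Tr_\nu\Hess_{f_i}$, with $\nu=\nabla f_i/|\nabla f_i|$.

For $i=1$ this is false, since $\partial_tf_1=9n\alpha^2$ and the trace is at most $6n\alpha^2$. For $i=2$, we have $t\leq r^2$, so $f_1\geq0$ gives $|s|\leq r/K$ and $|\nu'|^2\geq\frac12$. Then the trace is $2n-(2K+2)|\nu'|^2\leq-2$, while $\partial_tf_2=-1$. This proves the claim.

{\it Step 3: the corner.} For $0<t\leq t_0$, let $a(t)=\inf\{s>0:u(0,s,t)>0\}$. Then $0<a(t)\leq\frac14$, since $u_+\leq(q-\mu t)_+$. By Step 2, $u(0,s,t)=0$ for $0\leq s\leq a(t)$. By \eqr{e:retreat} and continuity,
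\begin{align}
	u\big(0,a(t+h),t\big)\geq\mu h\, .\notag
\end{align}
So $a$ is strictly increasing. For almost every $t$ it has a finite derivative, so $a(t+h)-a(t)\leq Ch$ for small $h$. At such a time, $s\mapsto u(0,s,t)$ vanishes to the left of $a(t)$, and its difference quotients from $a(t)$ to $a(t+h)$ are at least $\mu/C$. So it is not differentiable at $a(t)$.
\end{proof}

\begin{thebibliography}{ChGG}

\bibitem[A]{A} B. Andrews, {\it Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012), 1413--1418.

\bibitem[ALM]{ALM} B. Andrews, M. Langford and J. McCoy, {\it Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 23--32.

\bibitem[ACI]{ACI} S. Angenent, D. Chopp and T. Ilmanen, {\it A computed example of nonuniqueness of mean curvature flow in $\RR^3$}, Comm. Partial Differential Equations 20 (1995), 1937--1958.

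\bibitem[BK]{BK} R. Bamler and B. Kleiner, {\it On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem[BN]{BN} S. Brendle and K. Naff, {\it A local noncollapsing estimate for mean curvature flow}, arXiv:2103.15641.

\bibitem[ChGG]{ChGG} Y.-G. Chen, Y. Giga and S. Goto, {\it Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991), 749--786.

\bibitem[CMS]{CMS} O. Chodosh, C. Mantoulidis and F. Schulze, {\it Mean curvature flow with generic low-entropy initial data II}, arXiv:2309.03856.

\bibitem[ChG]{ChG} B. Chow and R. Gulliver, {\it Aleksandrov reflection and geometric evolution of hypersurfaces}, Comm. Anal. Geom. 9 (2001), 261--280.

\bibitem[CM1]{CM1} T. H. Colding and W. P. Minicozzi II, {\it Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012), 755--833.

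\bibitem[CM2]{CM2} \bysame, {\it Differentiability of the arrival time}, Comm. Pure Appl. Math. 69 (2016), 2349--2363.

\bibitem[CM3]{CM3} \bysame, {\it Regularity of the level set flow}, Comm. Pure Appl. Math. 71 (2018), 814--824.

\bibitem[CM4]{CM4} \bysame, {\it Level Set Method; partial regularity in $\RR^3$}, arXiv:2611.18988.

\bibitem[EH]{EH} K. Ecker and G. Huisken, {\it Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991), 547--569.

\bibitem[ES]{ES} L. C. Evans and J. Spruck, {\it Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991), 635--681.

\bibitem[G]{G} Y. Giga, {\it Surface evolution equations: a level set approach}, Birkh\"auser, 2006.

\bibitem[GGIS]{GGIS} Y. Giga, S. Goto, H. Ishii and M.-H. Sato, {\it Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains}, Indiana Univ. Math. J. 40 (1991), 443--470.

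\bibitem[HK]{HK} R. Haslhofer and B. Kleiner, {\it Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017), 511--546.

\bibitem[H]{H} G. Huisken, {\it Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem[I1]{I1} T. Ilmanen, {\it Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994), no. 520.

\bibitem[I2]{I2} \bysame, {\it Singularities of mean curvature flow of surfaces}, arXiv:2601.21133.

\bibitem[K]{K} N. Korevaar, {\it Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. 32 (1983), 603--614.

\bibitem[La]{La} H. B. Lawson, {\it Local rigidity theorems for minimal hypersurfaces}, Ann. of Math. 89 (1969), 187--197.

\bibitem[Li]{Li} G. Lieberman, {\it Second order parabolic differential equations}, World Scientific, 1996.

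\bibitem[OS]{OS} S. Osher and J. Sethian, {\it Fronts propagating with curvature-dependent speed: algorithms based on Hamilton--Jacobi formulations}, J. Comput. Phys. 79 (1988), 12--49.

\bibitem[SW]{SW} W. Sheng and X.-J. Wang, {\it Singularity profile in the mean curvature flow}, Methods Appl. Anal. 16 (2009), 139--155.

\bibitem[V]{V} J. J. L. Vel\'azquez, {\it Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa 21 (1994), 595--628.

\bibitem[W1]{W1} B. White, {\it The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000), 665--695.

\bibitem[W2]{W2} \bysame, {\it The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003), 123--138.

\bibitem[W3]{W3} \bysame, {\it A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005), 1487--1519.

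\end{thebibliography}

\end{document}
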